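# Wendel's formula at the central degree: the Wang–Williams conjecture for odd $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For odd $n$, we prove that a random Boolean function has threshold degree $(n-1)/2$ or $(n+1)/2$, each with probability $\frac12+O(n^C2^{-n/2})$. This completes the proof of a 1991 conjecture of Wang and Williams. The main step shows that $2^{n-1}-n^C$ random vertices of the cube impose independent conditions on real polynomials of degree less than $n/2$.

## 1. Introduction

The *threshold degree* $\operatorname{td}(f)$ of $f:\{0,1\}^n\to\{\pm1\}$ is the least degree of a real polynomial $p$ with $f(x)p(x)>0$ for all $x$. Let $N=2^n$ and let $f$ be uniformly random. Wang and Williams [WW] conjectured that for even $n$ the value $n/2$ has limiting probability $1$, and that for odd $n$ each of the values $(n\pm1)/2$ has limiting probability $1/2$.

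**Previous results.** Anthony [A1] and Alon proved that typically $\operatorname{td}(f)\ge\lfloor n/2\rfloor$. O'Donnell and Servedio [OS] proved the upper bound $n/2+O(\sqrt{n\log n})$. Recently Anthony [A2, Theorem 1] used binary Reed–Muller codes to prove
$$\Pr\big(\lfloor n/2\rfloor\le \operatorname{td}(f)\le\lceil n/2\rceil\big)\ge 1-\exp(-c2^{n/2}/n).\tag{1}$$
This settles the even case, and he states the equal split for odd $n$ as open. Counting gives $\Pr(\operatorname{td}(f)\le (n-1)/2)\le\frac12$. The best lower bound I know in the literature is $2^{-O(N\log n/n)}$, which follows from [A3].

**New results.** From now on $n=2d+1$ is large. Polynomials of degree at most $d$ on the cube form a space of dimension $N/2$.

**Theorem 1.** There is an absolute constant $C$ such that
$$\tfrac12-n^C2^{-n/2}\le\Pr(\operatorname{td}(f)\le d)\le\tfrac12 .$$
With (1), this proves the Wang–Williams conjecture.

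In particular, the classical upper bound on the number of polynomial threshold functions is asymptotically attained at degree $(n-1)/2$. This is a new case of [BV, Conjecture 8.2].

Let $v_x\in\mathbb R^{N/2}$ list the values at $x$ of the multilinear monomials of degree at most $d$. Call a set of vertices *independent* if its vectors $v_x$ are linearly independent over $\mathbb R$.

**Theorem 2.** There are $c>0$ and an integer $C$ such that a uniformly random set of $N/2-n^C$ vertices is independent with probability at least $1-e^{-cn^2}$.

The corresponding estimate in [A2] has a slack of order $N/\sqrt n$, whereas Theorem 1 needs slack $o(\sqrt N)$. We make no claim over $\mathbb F_2$.

**The idea.** We have $\operatorname{td}(f)\le d$ exactly when the origin is outside the convex hull of the $N$ independent symmetric vectors $f(x)v_x$. In general position, Wendel's formula [We] would give probability exactly $1/2$. These vectors are far from general position. We use Tikhomirov's observation [Ti] that Wendel's formula always survives as a one-sided bound, and the loss is a degeneracy probability, which he controls by showing that null vectors of a random matrix are spread out. His vectors have independent coordinates, so the matrix estimates here are different.

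*Proof of Theorem 1 from Theorem 2.* The upper bound is the one-sided Wendel inequality [Ti, Proposition 2.1].

The functions with $\operatorname{td}(f)\le d$ correspond to the regions of the arrangement $\{v_x^\perp\}$. By Zuev's inequality [BV, Lemma 2.2], there are at least as many regions as intersection subspaces. Sets $S$ such that $S\cup\{x\}$ is independent for every $x$ give distinct intersection subspaces. By Theorem 2, for each $k<N/2-n^C$, all but a fraction $Ne^{-cn^2}$ of the $k$-sets have this property. Hence
$$\Pr(\operatorname{td}(f)\le d)\ge(1-Ne^{-cn^2})\Pr\big(\mathrm{Bin}(N,\tfrac12)<N/2-n^C\big)=\tfrac12-O(n^CN^{-1/2}).\qquad\square$$

**Outline.** Section 3 shows that random Gaussian elimination in an orthogonal matrix with small entries and a spectral gap runs almost to the end. Our matrix has entries of size $n^{-1/2}$, which is too large. Sections 4–6 show that eliminating all but a sparse set of vertices leaves a matrix to which Section 3 applies. The martingale view of elimination is inspired by [KS] and by flow methods for band matrices [YY]. The rescaling step is a perturbative form of Forster's transform [F].

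## 2. Conventions and tools

"With overwhelming probability" (w.o.p.) means with probability at least $1-e^{-cn^2}$. Such statements survive union bounds over $2^{O(n)}$ events. Constants $C,c$ may depend on fixed parameters, and $n$ is large in terms of these.

Vectors are identified with diagonal matrices when they act by multiplication. Subscripts denote restriction, $\circ$ is the entrywise product, and $\|\cdot\|$ is the Euclidean or operator norm. We use the following standard results.

**(B) Bonami's inequality** [O]. A polynomial $g$ of degree $s$ in independent uniform signs satisfies $\|g\|_{L^p}\le(p-1)^{s/2}\|g\|_{L^2}$ for $p\ge2$.

**(ES) Efron–Stein inequalities** [BBLM]. Let $g^z$ be $g$ with its $z$-th independent input resampled. For $p\in\{2,4\}$,
$$\|g-\mathbb Eg\|_{L^p}\le C\Big\|\big(\textstyle\sum_z(g-g^z)^2\big)^{1/2}\Big\|_{L^p},$$
with $C=1$ for $p=2$.

**(T) Talagrand's convex distance inequality** [Ta]. Let $D$ be a vector of independent signs and let $\Pr(D\in\mathcal A)\ge\frac12$. W.o.p. there is a probability measure $\pi$ on $\mathcal A$, depending on $D$, such that the numbers $p_z=\pi\{\tilde D:\tilde D_z\ne D_z\}$ satisfy $\|p\|\le n$.

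**(F) Matrix Freedman inequality** [Tr]. A symmetric matrix martingale of dimension at most $N$, with increments of norm at most $b$ and predictable quadratic variation of norm at most $v$, stays w.o.p. within $C(n\sqrt v+n^2b)$ of its starting point.

**(C) Adapted Chernoff bound.** For adapted matrices $0\preceq X_i\preceq b$ of dimension at most $N$, w.o.p.
$$\tfrac12\sum\mathbb E_{i-1}X_i-n^2b\preceq\sum X_i\preceq2\sum\mathbb E_{i-1}X_i+n^2b .$$
This is Markov's inequality for the trace-exponential supermartingale of [Tr], using $\log\mathbb Ee^{X}\preceq2\mathbb EX$ and $\log\mathbb Ee^{-X}\preceq-\frac12\mathbb EX$ for $0\preceq X\preceq1$.

## 3. Random elimination in a flat reflection

A *reflection* is a real symmetric orthogonal matrix $J$. Let $I$ be its index set and $V^\pm$ its eigenspaces. The matrix $T=J\circ J$ is doubly stochastic. Let $\lambda(J)$ be its largest eigenvalue on $\mathbf 1^\perp$. For diagonal $f$,
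$$\|[J,f]\|_{HS}^2=2\langle f,(1-T)f\rangle.\tag{2}$$

Given signs $D_x$ and $Z\subseteq I$, put $Z^\pm=\{z\in Z:D_z=\pm1\}$. Call $Z$ *free* if no nonzero vector of $V^+$ is supported on $Z^+$ and no nonzero vector of $V^-$ is supported on $Z^-$. Equivalently, $(D-J)_{ZZ}$ is invertible. Indeed, a null vector $q$ of this block satisfies $Jq=Dq$ by comparing norms, and then $q_{Z^\pm}\in V^\pm$.

For free $Z$ and $I'=I\setminus Z$, define
$$J/Z=J_{I'I'}+J_{I'Z}\big((D-J)_{ZZ}\big)^{-1}J_{ZI'} .$$
This matrix acts as $\pm1$ on $\{q_{I'}:q\in V^\pm,\ q_{Z^\mp}=0\}$. These spaces have dimensions at least $\dim V^\pm-|Z^\mp|$, which sum to $|I'|$. So $J/Z$ is a reflection, and
$$\operatorname{tr}(J/Z)=\operatorname{tr}J+\sum_{z\in Z}D_z.\tag{3}$$
If $Z'$ is free for $J/Z$, then $Z\cup Z'$ is free for $J$.

A *rescaling* of $J$ replaces $V^\pm$ by $w^{\pm1}V^\pm$ for a positive diagonal matrix $w$. It changes neither the trace nor the free sets.

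Put $\gamma=n^{-140}$ and $\delta=\gamma^2$.

**Proposition 3.** There is an absolute integer $C_1$ with the following property. Let $J$ be a reflection of size at most $N$ with $\max|J_{xy}|\le n^{-C_1}$ and $\lambda(J)\le1-\gamma$. Give the indices independent uniform signs and an independent uniform order. Then w.o.p., if $\operatorname{tr}J+\sum_xD_x=0$, all but the last $n^{3C_1}$ indices form a free set.

The proof iterates the next lemma, whose constants are absolute.

**Lemma 4.** Let $\nu\le\delta^{10}$, $\nu^{-5}\le m\le N$ and $0\le\lambda\le1-\gamma$. Let $J$ be a reflection of size $m$ with $|J_{xx}|\le\nu^2$ and $\|Je_x\|_4\le\nu$ for all $x$, and with $\lambda(J)\le\lambda$. Choose a uniform set $Z$ of $\lfloor\delta m\rfloor$ indices with uniform signs. W.o.p. $Z$ is free, and $J/Z$ has a rescaling $J'$ with constant diagonal such that
$$\max_x\|J'e_x\|_4\le\nu\big(1+C\delta(\lambda+\delta)\big),\qquad \lambda(J')\le\lambda-\delta\lambda(1-\lambda)+C\delta^2 .$$

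*Proof.* Eliminate one uniformly chosen index at a time. Write $J$, $T$, $h$ and $I$ for the current matrix, its entrywise square, its diagonal and its index set. Let $T_0$ be the initial $T$, and put $\mu_x=\|Je_x\|_4^4$. Stop if one of the following fails:
$$\|h\|_\infty\le n^3\nu^2,\qquad\max_x\mu_x\le2\nu^4,\qquad\|T-(T_0)_{II}\|\le3\delta .$$
The estimates below show that w.o.p. we never stop. Eliminating $z$ adds $\xi J_{xz}J_{zy}$ to $J_{xy}$, where $\xi=1/(D_z-h_z)$. Given $z$, we have $|\xi|\le2$, $\mathbb E\xi=O(n^3\nu^2)$ and $\mathbb E\xi^2=1+O(n^3\nu^2)$.

*The diagonal.* The increment $\xi T_{xz}$ of $h_x$ has mean $O(n^3\nu^2/m)$, second moment $O(\nu^4/m)$ and size $O(\nu^2)$. By (F), the total change is $O(n^2\nu^2)$.

*The rows.* Put $w_y=J_{xy}^3$. The increment of $\mu_x$ is at most
$$\Delta=4\xi J_{xz}(Jw)_z+CT_{xz}(T^2)_{xz}+CT_{xz}^2\mu_z .$$
We have $\|Jw\|\le C\nu^3$, and Hölder's inequality gives $\|Jw\|_\infty\le C\nu^4$. Hence
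$$\sum_zT_{xz}(Jw)_z^2\le\mu_x^{1/2}\|Jw\|_\infty\|Jw\|\le C\nu^9 .$$
Also $(T^2)_{xz}\le2\nu^4$ and $(T^3)_{xx}\le(\lambda+3\delta)\mu_x+2/m$. It follows that
$$|\Delta|\le C\nu^5,\qquad\mathbb E\Delta^2\le C\nu^9/m,\qquad\mathbb E\Delta\le C(\lambda+\delta)\nu^4/m .$$
By (F), $\mu_x\le\nu^4(1+C\delta(\lambda+\delta))$ throughout.

*The spectrum.* Let $E_z=\operatorname{diag}(Je_z)$ and $t_z=Te_z$. Before row and column $z$ are deleted, the increment of $T$ is $X=2\xi E_zJE_z+\xi^2t_zt_z^{\mathsf T}$. Since $\pm E_zJE_z\preceq E_z^2$ and $\sum_zE_z^2=1$,
$$\|X\|\le C\nu^2,\qquad\|\mathbb EX^2\|\le C\nu^2/m,\qquad\mathbb EX=T^2/|I|+O(n^3\nu^2/m).$$
Pad these increments with zeros. By (F), their martingale part has norm at most $\delta^2$. Moreover $T^2\preceq(T_0^2)_{II}+C\delta$. So on the final index set $I'$,
$$T\preceq(T_0+\delta T_0^2)_{I'I'}+C\delta^2 .$$

Let $M$ be the positive part of $T_0+\delta T_0^2$ on $\mathbf 1^\perp$, with $M\mathbf 1=0$. Then $\|M\|\le\lambda+\delta\lambda^2$ and $M_{xx}\le2\|T_0e_x\|\le2\nu^2$. The set $I'$ is uniform, so w.o.p.
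$$\|M_{I'I'}\|=\Big\|\sum_{x\in I'}M^{1/2}e_xe_x^{\mathsf T}M^{1/2}\Big\|\le(1-\delta)\|M\|+\delta^2 .$$
Here we apply (F) to independent sampling and condition on the sample size, which costs a factor at most $m+1$. This gives the stated bound for $\lambda(J/Z)$.

*Rescaling.* An infinitesimal rescaling by $u$ gives $\dot J=u-JuJ$, and so $\dot h=(1-T)u$. Start from $J/Z$, with diagonal $h^0$ of mean $\bar h$. For time $1$, use the solution $u\perp\mathbf 1$ of $(1-T)u=\bar h\mathbf 1-h^0$.

While $\lambda(J)\le1-\gamma/4$, expanding $(1-T)^{-1}$ in powers of $(1+T)/2$ gives
$$\|u\|_\infty\le\|h^0\|_\infty\sum_{j\ge0}\min\big(1,\sqrt m(1-\gamma/8)^j\big)\le Cn^4\nu^2/\gamma\le\delta^2\nu .$$
Thus $J$ moves by at most $2\delta^2\nu$ in operator norm. By Cauchy–Schwarz on its rows, $T$ moves by at most twice that. So the flow exists up to time $1$, preserves the stated bounds, and ends with constant diagonal. $\square$

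*Proof of Proposition 3.* Put $\nu_0=n^{-C_1/2}$ and $\lambda_0=1-\gamma$, and define $\nu_j,\lambda_j$ by the recursions of Lemma 4. At most $2n/\delta$ rounds occur.

While $\lambda_j\ge\frac12$, the gap $1-\lambda_j$ grows by a factor at least $1+\delta/3$ per round. Afterwards $\lambda_{j+1}\le(1-\delta/2)\lambda_j+C\delta^2$. Hence $\sum_j\delta(\lambda_j+\delta)=O(\log n)$, and $\nu_j\le n^{O(1)}\nu_0\le\delta^{10}$ if $C_1$ is large.

Apply Lemma 4 as long as the current size $m$ is at least $\nu_0^{-5}$ and the diagonal is bounded by $\nu_0^2$. W.o.p., for every $m$, the last $m$ signs have sum at most $n\sqrt m$ in absolute value. If $\operatorname{tr}J+\sum D_x=0$, then (3) bounds the constant diagonal by $n/\sqrt m$, which is at most $\nu_0^2$ for $m\ge\nu_0^{-5}$. So the process ends only when $m<\nu_0^{-5}\le n^{3C_1}$. $\square$

## 4. Typical resolvent estimates

Let $A_j$ be the matrix of the relation "Hamming distance $j$" on the cube, and put $\tau=A_1/\sqrt n$. A Walsh character of degree $i$ has eigenvalue $(n-2i)/\sqrt n$. Therefore
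$$H=\operatorname{sgn}\tau$$
is a reflection of trace zero, and its space $V^+$ consists of the polynomials of degree at most $d$. A set is independent exactly when it supports no nonzero vector of $V^-$.

The entries of $H$ are the Fourier coefficients of majority. We have $H_{xx}=0$, and $|H_{xy}|\sim\sqrt{2/(\pi n)}$ for neighbours and antipodes. Otherwise $H_{xy}^2\le1/n$ by symmetry.

We use the pseudometric $\rho(x,y)=\min(|x-y|,n-|x-y|)$, where $|x-y|$ is Hamming distance. Its balls $B(x,r)$ have $O(n^r)$ points for fixed $r$. A matrix is *radial* if its entries depend only on $|x-y|$, or equivalently if it is a function of $\tau$.

Let $D$ be diagonal with independent uniform signs. For $0<\eta\le\frac12$ put
$$\zeta=1-\eta,\qquad U=HD,\qquad Y=H-D,\qquad G=G_\eta=(H-\zeta D)^{-1}=\sum_{t\ge0}\zeta^tU^tH .$$
The matrix $G$ is symmetric, with operator absolute value $|G|=(\eta^2+\zeta Y^2)^{-1/2}$.

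**Proposition 5.** Fix integers $a,k\ge1$, and let $\eta\ge n^{-a}$.

(i) For each $x$, with probability $1-n^{-\omega(1)}$, the following hold for all $y$:
$$|G_{xx}|\le n^{-1/3},\qquad|G_{xy}-H_{xy}|\le n^{-2/3}\ \text{ if }|x-y|=1,\qquad|G_{xy}|\le n^{-k/2}\ \text{ if }\rho(x,y)>k .$$

(ii) Let $\psi$ be radial, with $\|\psi\|=O(1)$ and $\psi_{xy}=0$ for $\rho(x,y)\le k$. Let $\mathcal B$ be a ball of fixed radius, and put $W=(1-\zeta U)^{-1}\psi$. With probability $1-o(1)$,
$$\|W1_{\mathcal B}\|\le C\eta^{-1/2},\qquad|W_{zy}|\le n^{-1/5-\min(\rho(y,z),k)/2}\quad(y\in\mathcal B,\text{ all }z).$$

*Proof.* The terms with $t>n^{a+1}$ contribute $O(n^ae^{-n})$ to the series, so all lengths below are $O(n^{a+1})$. Put $T=H\circ H$ and $t_0=\lceil\log^2n\rceil$. We write $\varepsilon$ for quantities bounded by $\exp(-c\log^3n)$.

**Step 1: words.** Let $D'$ be an independent copy of $D$. A *word of length $t$* is a product $M=HF_1H\cdots F_{t-1}H$, where $F_1,\dots,F_{t-1}$ are consecutive terms of the sequence
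$$\dots,D',\ D',\ D'D,\ D,\ D,\dots$$
A superscript $z$ means that $(D_z,D'_z)$ has been resampled. Telescoping gives
$$|M_{xy}-M^z_{xy}|\le2\sum|M'_{xz}|\,|(M'')^z_{zy}|,\tag{4}$$
where the sum runs over the splittings $M=M'F_sM''$.

For $t=2$ we have $\mathbb EM=0$. For $t\ge3$, the matrix $\mathbb EM$ is radial and so commutes with $H$. Thus $\mathbb EM=\mathbb E[F_1M^*F_{t-1}]$, where $M^*$ is the inner word of length $t-2$.

If $F_1=F_{t-1}$, then all the $F_i$ coincide, $M$ is conjugate to $H$ or to $F_1$, and $\mathbb EM_{xx}=0$. For all other entries and words, the sign $(F_1)_x(F_{t-1})_y$ has mean zero in $(D_x,D'_x)$. So $|\mathbb EM_{xy}|\le\mathbb E|M^*_{xy}-(M^*)^x_{xy}|$, and (4) gives
$$|\mathbb EM_{xy}|\le2\sum\|M'_{xx}\|_{L^2}\|M''_{xy}\|_{L^2},\tag{5}$$
where the sum runs over the splittings of $M^*$.

**Step 2: short words.** We claim that
$$\mathbb EM_{xy}^2\le K_t\sum_{(t+2)/3\le j\le t}(T^j)_{xy},\qquad K_t=(2t)^{6t\log_2t}.\tag{6}$$
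This is clear for $t=1$. An entry of a word of length $s$ has degree at most $s$. Let $g,g'$ be entries of words of lengths $s,s'$, with $s+s'\le t$ and $u=\min(s,s')$. Hölder's inequality with exponents $2t$ and $2t/(t-1)$, together with (B), gives
$$\mathbb E(gg')^2\le9(2t)^u\,\mathbb Eg^2\,\mathbb Eg'^2 .$$
Apply (ES), (4), (5) and induction. Every product has $s+s'\ge t-2$, so the exponents $j$ stay in the stated range. The constant obtained is at most $40t^3\max_{s,s'}(2t)^uK_sK_{s'}$. This is at most $K_t$, because $s\log_2s+s'\log_2s'+u\le t\log_2t$. This proves (6).

The eigenvalue of $T$ on a character of degree $i$ is $\mathbb E[\operatorname{sgn}(X+X')\operatorname{sgn}(X-X')]$, where $X,X'$ are independent sums of $n-i$ and $i$ signs. By the Berry–Esseen theorem it is $O(|1-2i/n|+n^{-1/2})$. So all but a fraction $e^{-cn^{1/3}}$ of the eigenvalues have modulus at most $n^{-1/3}$.

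For a random matrix put $\langle\!\langle X\rangle\!\rangle=(\mathbb E\|X\|_{HS}^2/N)^{1/2}$. To a word $M$ of length $s$ attach the two matrices $(M_{zy}^2)_{z,y}$ and $((M^z_{zy})^2)_{z,y}$. Both have row sums $1$, and the first has column sums $1$. The second has column sums at most $4s^2$, by (4) with $x=z$ and the two samples exchanged. So both have norm at most $2s$.

Let $S$ be either matrix, with $s\le3t_0$. Let $X$ be any entrywise nonnegative random matrix with $\|X\|\le n^{O(1)}$. Then
$$\langle\!\langle SX\rangle\!\rangle,\ \langle\!\langle XS\rangle\!\rangle\le n^{-s/10}\langle\!\langle X\rangle\!\rangle+e^{-\log^4n}.\tag{7}$$
To see this, take $p=\log^5n$. By (B), $S_{zy}\le e^2p^s\,\mathbb ES_{zy}$ except with probability $e^{-p}$. By Cauchy–Schwarz and (B), the exceptional entries form a matrix $S^*$ with $\langle\!\langle S^*\rangle\!\rangle\le e^{-p/5}$. By (6), entrywise,
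$$S\le n^{o(s)}\sum_{s/3\le j\le s}T^j+S^* .$$
The eigenvalue bound now gives (7). No independence of $S$ and $X$ is needed.

**Step 3: long words.** Let $\varphi_t$ be the maximum of $(\mathbb E\|Me_x\|_4^4)^{1/4}$ over words of length $t$. Taking $X=1$ in (7) gives $\varphi_t\le2n^{-t/20}$ for $t\le3t_0$. By (ES), (4) and (5), a maximizing word satisfies
$$\varphi_t\le2\sum_{s+s'=t-2}\varphi_s\varphi_{s'}+C\sum_{s+s'=t}\langle\!\langle S_sS'_{s'}\rangle\!\rangle^{1/2},$$
where $S_s$ and $S'_{s'}$ are matrices attached to words of lengths $s$ and $s'$.

Let $\Phi(t)=\max_{t_0\le s\le t}\varphi_s$, and suppose $t>3t_0$. By (7), a term with $u=\min(s,s')\le t_0$ is at most $Cn^{-u/20}\Phi(t)+\varepsilon$. Every other term is at most $Ct\,\Phi(t/2)$. Hence
$$\Phi(t)\le Ct^2\Phi(t/2)+\varepsilon .$$
There are $O(\log n)$ halvings, which lose only $\exp(O(\log^2n))$ in total, while $\Phi(3t_0)\le\varepsilon$. We conclude that
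$$\varphi_t\le2n^{-t/20}+\varepsilon.\tag{8}$$

**Step 4: the matrices $U^t\psi$.** We have $\mathbb EU=0$. For $t\ge2$,
$$\|(\mathbb EU^t)e_x\|^2=\mathbb E\big[(D'H)^t(HD)^t\big]_{xx}=\mathbb E[D'_xM_{xx}D_x],\tag{9}$$
where $M$ is a word of length $2t-2$. So (9) is at most $\varphi_{2t-2}$.

For any radial $\psi$ of bounded norm, put $\beta_t=(\mathbb E\|U^t\psi e_x\|_4^4)^{1/4}$. Telescoping gives
$$U^t\psi-(U^t\psi)^z=\sum_{s=1}^tU^{s-1}H(D-D^z)(U^{t-s}\psi)^z.\tag{10}$$
As in Step 2, the matrix with $(z,y)$ entry $((U^{t-s}\psi)^z_{zy})^2$ has norm $O(t)$. So (ES) and (7)–(9) give
$$\beta_t\le Cn^{-t/40}+C\sum_{s\le\min(t,t_0)}n^{-s/20}\beta_{t-s}+\varepsilon .$$
By induction, $\beta_t\le Cn^{-t/40}+\varepsilon$.

The same bound holds for $H\psi$, and $(\psi U^{s-1}H)^{\mathsf T}=U^{s-1}H\psi$. Multiply (10) on the left by $\psi$, and apply (ES), Cauchy–Schwarz and (9). This gives
$$\|(\psi U^t\psi)_{xy}\|_{L^2}\le Ct\,n^{-(t-1)/40}+\varepsilon.\tag{11}$$

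**Step 5: conclusion.** Given $A$, Steps 3 and 4 provide a constant $t_1$ such that the terms with $t\ge t_1$ contribute at most $n^{-A}$ to the expected sup norm of a column of $G$ or $W$. It remains to treat bounded $t$.

Suppose polynomials $g_y$ of bounded degree satisfy $\sum_y\mathbb Eg_y^2=O(1)$ and $\mathbb Eg_y^2\le\sigma^2$, where $\sigma\ge n^{-O(1)}$. Then (B) and Markov's inequality give $\max_y|g_y|\le n^{0.01}\sigma$ with probability $1-n^{-\omega(1)}$. So it suffices to bound second moments.

The second-moment matrices are radial and nonnegative, with bounded row sums. Such a matrix $\mu$ has entries $O(n^{-k-1})$ where $\rho>k$. Write $m_k(\mu)$ for the mass of row $x$ on $B(x,k)$. Since $|B(x,k)|=O(n^k)$, any two such matrices satisfy
$$m_k(\mu'\mu)\le Cm_k(\mu)+C/n.\tag{12}$$

We have $m_0(T)=O(1/n)$. Two steps of $\rho$-length one use the same coordinate with probability $1/n$, and longer steps are covered by (12). Hence $m_1(T^j)=O(1/n)$ for $j\ge2$. By (6), a word of bounded length $t\ge2$ has second moments $O(1/n)$ on the diagonal and $O(n^{-2})$ at neighbours. This proves (i).

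For (ii), let $\mu_t=\mathbb E[(U^t\psi)\circ(U^t\psi)]$. By (10), (ES) and (B), $\mu_t$ is bounded entrywise by the entrywise square of $\mathbb EU^t\psi$ plus finitely many terms $\mu'\mu_{t-s}$ with $s\ge1$. By (9) and (6), the first part has row sums $O(n^{-1/2})$. Since $m_k(\mu_0)=0$, (12) gives $m_k(\mu_t)=O(n^{-1/2})$. This yields the entrywise bound on $W$.

Finally, if $b$ is supported on $\mathcal B$, the identity $Wb-\psi b=\zeta UWb$ gives
$$(1-\zeta^2)\|Wb\|^2\le2\langle\psi b,Wb\rangle=2\sum_t\zeta^t\langle b,\psi U^t\psi b\rangle .$$
By (11), with probability $1-o(1)$ this is at most $C\|b\|^2$ for all such $b$. $\square$

## 5. Estimates with overwhelming probability

Let $P^\pm$ be the projections onto $V^\pm$, and let $q_\pm$ be the restriction of $q$ to $\{D=\pm1\}$. Then $Yq_\pm=\mp2P^\mp q_\pm$, so
$$\|Yq\|^2=4\|P^-q_+\|^2+4\|P^+q_-\|^2.\tag{13}$$
The next lemma shows that approximate null vectors of $Y$ cannot concentrate on any small ball, even one whose signs are atypical.

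**Lemma 6.** Fix integers $a,r$. W.o.p., $\|1_{\mathcal B}|G_\eta|1_{\mathcal B}\|\le C\log n$ for all $\eta\ge n^{-a}$ and all balls $\mathcal B$ of radius $r$.

*Proof.* Put $[q]=\sqrt\eta\|q\|+\|Yq\|/\sqrt\eta$. We show that for each dyadic $\eta\ge n^{-a}$ and each $\mathcal B=B(x,r)$, w.o.p.
$$\|q_{\mathcal B}\|\le C[q]\quad\text{for all }q.\tag{14}$$
The spectral projection $\Pi$ onto $\{|Y|\le\eta\}$ then satisfies $\|1_{\mathcal B}\Pi\|^2\le C\eta$. Summing over dyadic scales proves the lemma.

By (13), we may assume $q=q_+$. The case $q=q_-$ is the same with $\tau$ replaced by $-\tau$.

Let $k=r+a+3$. There is a radial $\psi$ as in Proposition 5(ii) that equals the identity on $V^+$. To construct it, split the characters by the parity of their degree. On each class use the symbol $1-g(t)1_{[-1,0)}(t)$, where $t$ is the eigenvalue of $\tau$. Choose the polynomial $g$ of degree at most $k$ so that the symbol is orthogonal to $1,t,\dots,t^k$ on that class.

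The law of $t$ on each class converges, with its moments, to the standard Gaussian. Hence $g$ exists and has bounded coefficients. For $j\le k$, the symbol of $A_j$ is a polynomial of degree $j$ in $t$, and that of $A_{n-j}$ is the same polynomial times the parity sign. So $\psi$ vanishes where $\rho\le k$.

Apply (T) to the event of Proposition 5(ii). For $\tilde D$ in this event, with corresponding matrix $\tilde W$,
$$\psi q=\tilde W^{\mathsf T}(q-\zeta\tilde DHq)=\tilde W^{\mathsf T}(1-\tilde DD)q+\tilde W^{\mathsf T}\tilde D(\eta Dq-\zeta Yq).$$
On $\mathcal B$, the last term has norm at most $C[q]$. Also $\|q-\psi q\|\le C\|P^-q\|\le C[q]$. After averaging over $\pi$, the first term has, at $y\in\mathcal B$, modulus at most
$$2n^{-1/5}\sum_zn^{-\min(\rho(y,z),k)/2}\,p_z|q_z| .$$

The terms with $\rho(y,z)>k$ contribute a vector of norm $O(n^{1+(r-k)/2}\|q\|)\le[q]$. For the others, note that the matrix $(n^{-\rho(y,z)/2})$ has bounded norm on any ball of fixed radius about $x$. This follows from Schur's test with weights $n^{-\rho(x,y)/2}$, since $O(n^i)$ points $z$ of the ball satisfy $\rho(x,z)+\rho(z,y)=\rho(x,y)+2i$. Therefore
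$$\|q_{B(x,r)}\|\le C[q]+Cn^{-1/5}\|q_{B(x,r+k)}\| .$$
Iterating $3a$ times, with increasing fixed radii, proves (14). $\square$

Fix $R\ge10$ and two scales $\eta,\eta'\ge n^{-a}$. Let $\mathcal A_x$ be the event that Proposition 5(i) holds at $x$ for both scales, with $k=R$ and with $k=R+2a$. Call $x$ *good* if
$$\Pr(\mathcal A_x\mid D_{B(x,R)})\ge\tfrac12\quad\text{for both values of }D_x .$$
Goodness depends only on the signs in $B(x,R)\setminus\{x\}$. It fails with probability $n^{-\omega(1)}$.

**Lemma 7.** W.o.p., at both scales, every good $x$ satisfies
$$|G_{xx}|\le2n^{-1/3},\qquad|G_{xy}-H_{xy}|\le2n^{-2/3}\ \text{ if }|x-y|=1,\qquad|G_{xy}|\le n^{2-R/2}\ \text{ if }\rho(x,y)>R .$$

*Proof.* Condition on the signs in $B(x,R)$ and apply (T) to $\mathcal A_x$. The resolvent identity gives
$$Ge_x-\mathbb E_\pi\tilde Ge_x=Gs,\qquad s=\zeta\,\mathbb E_\pi(D-\tilde D)\tilde Ge_x .$$
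The vector $s$ vanishes on $B(x,R)$. Its part $s_1$ in $B(x,R+2a)$ has norm at most $2n^{1-R/2}$. The rest, $s_2$, has norm at most $2n^{1-R/2-a}$. For every $y$, Lemma 6 gives
$$|(Gs_1)_y|\le\langle e_y,|G|e_y\rangle^{1/2}\langle s_1,|G|s_1\rangle^{1/2}\le C\|s_1\|\log n .$$
Finally $\|Gs_2\|\le n^a\|s_2\|$. $\square$

## 6. Reduction to a flat reflection

### 6.1 An uncertainty principle

**Lemma 8.** For every integer $b\ge1$ there is $r_b$ with the following property. If $B$ has at most $n^b$ points in each Hamming ball of radius $r_b$, then for all $D$ and $q$,
$$\|q\|^2\le Cn\big(\|q_{B^c}\|^2+\|Yq\|^2\big).$$

*Proof.* Consider the convex cone of vectors of Gaussian moments $(\mathbb E\,t^ip(t))_{i\le2b}$, where $p$ ranges over polynomials nonnegative on $[0,\infty)$. This cone is the whole space. Otherwise some nonzero polynomial $g$ satisfies $\mathbb E\,gp\ge0$ for all such $p$. Taking $p=s^2$ and $p=ts^2$, and using density of polynomials, gives $g\ge0$ and $tg\ge0$ everywhere. Then $g$ vanishes for $t<0$, a contradiction.

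So there is a polynomial $\phi$ with $\phi\ge2$ on $[0,\infty)$ that is a combination of Hermite polynomials of degrees greater than $2b$. Let $k=\deg\phi$.

The recurrence $A_1A_j=(j+1)A_{j+1}+(n-j+1)A_{j-1}$ shows that $j!\,n^{-j/2}A_j$ is a polynomial in $\tau$ converging coefficientwise to the $j$-th Hermite polynomial. We therefore obtain polynomials $\phi_n\to\phi$ with $\phi_n\ge1$ on $[0,\infty)$ and
$$\phi_n(\tau)=\sum_{2b<j\le k}c_jn^{-j/2}A_j .$$

Put $r_b=2k(b+1)$. Treating $|t|\le n^{1/k}$ and $|t|>n^{1/k}$ separately gives
$$\phi_n(t)\ge1-Cn1_{t<0}-Cn^{-2b-1}t^{r_b}.$$
Let $v$ be a unit vector supported on $B$. Row sums give $\langle v,\phi_n(\tau)v\rangle=O(n^{-1/2})$. They also give $\langle v,\tau^{r_b}v\rangle=O(n^b)$, since $\tau^{r_b}$ has bounded entries. Hence $\|P^-v\|^2\ge c/n$, and symmetrically $\|P^+v\|^2\ge c/n$. Apply this to the restrictions of $q_\pm$ to $B$ and use (13). $\square$

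### 6.2 The surviving vertices

Fix an integer $L\ge100$ with $\sigma:=n^{23-L/2}\le n^{-C_1}$, and put $R=4L$. Then fix an integer $\ell$ sufficiently large in terms of $R$, and put
$$\theta=n^{-\ell},\qquad\eta=\theta n^{-L},\qquad\eta'=n\theta,\qquad a=\ell+L .$$
Goodness refers to these parameters, and $G=G_\eta$.

Let $Z_1,Z_2$ be independent $\theta$-random sets of vertices, independent of $D$. Scan the cube twice in a fixed order. In scan $i$, accept $x$ if $x\in Z_i$ and $x$ has $\rho$-distance greater than $R$ from all previously accepted points. Let $Q_i$ be the set of good points accepted in scan $i$, and let $Q=Q_1\cup Q_2$.

The goodness of an accepted point does not depend on the sign of any accepted point. Consequently, **given $Z_1$, $Z_2$, $Q$ and the signs outside $Q$, the signs on $Q$ are independent and uniform.**

Call $x$ *eligible* if it is good and $\rho(x,Z_1\cup Z_2)>R$. Call $x$ *positive* if $D_x=1$. Let $B_1$ be the set of $x$ at which one of the following fails.

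1. All points within Hamming distance $3$ of $x$ are eligible.
2. The point $x$ has a positive neighbour. Any two positive points within Hamming distance $2$ of $x$ are joined by a positive path of length at most $6$ staying within Hamming distance $3$ of $x$.

Condition 2 fails with probability $e^{-cn}$: take a path through $x$ and shift it in each unused coordinate direction. Let $B_2$ be the Hamming $3R$-neighbourhood of $B_1$.

Both sets have density $O(n^{4R+3}\theta)$ in expectation. Membership of $x$ depends only on the variables in $B(x,r)$, where $r=R+3$ for $B_1$ and $r=4R+3$ for $B_2$. Colour the cube with $O(n^{2r})$ colours so that the indicators within each colour are independent. By (C), for each fixed set $A$, w.o.p.
$$|A\cap B_i|\le Cn^{4R+3}\theta|A|+Cn^{2r+2}.$$
For large $\ell$, the following therefore hold w.o.p.

**(a)** $|B_2|=o(N)$, and Lemma 8 applies to $B_2$ with $b=9R$.

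**(b)** If $x,y\notin B_2$ and $|x-y|\ge n/4$, a uniformly random geodesic from $x$ to $y$ avoids $B_1$ with probability at least $\frac12$.

For (b), the first and last $3R$ vertices avoid $B_1$ automatically. Each other vertex is uniform on a fixed set of size at least $cn^{3R}$, in which $B_1$ has density at most $n^{-2}$.

### 6.3 A stability estimate

If $F$ is diagonal and $(H-F)q=u$, then $\|Hq\|=\|q\|$ gives
$$\langle q,(1-F^2)q\rangle=\|u\|^2+2\langle u,Fq\rangle.\tag{15}$$

Put $\Lambda=|G|^{-1}$ and $\mathcal M(q)^2=\theta\|q\|^2+\langle q,\Lambda q\rangle$. Condition on $D$, and apply (C) along the scans to the matrices $|G|^{1/2}e_xe_x^{\mathsf T}|G|^{1/2}$. Their norms are $O(\log n)$ by Lemma 6. Each good point that is unblocked at its turn is selected with conditional probability $\theta$, and these points include all eligible points. So w.o.p., for all $q$ and $x$,
$$\|q_{Q\cup\{x\}}\|\le n^2\mathcal M(q),\qquad\tfrac\theta2\|q_{B_2^c}\|^2\le\|q_{Q_1}\|^2+n^3\langle q,\Lambda q\rangle.\tag{16}$$
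The scalar version gives $|Q|\ge\theta N/4$. Since $Y^2\preceq4\Lambda$, (a) and (16) give
$$\mathcal M(q)^2\le n^5\big(\|q_{Q_1}\|^2+\langle q,\Lambda q\rangle\big).\tag{17}$$

**Lemma 9.** Assume (16) and (17). Let $Q'\in\{Q_1,Q\}$, and let $F$ be diagonal with $F=D$ off $Q'$ and $|F|\le\frac12$ on $Q'$. Then $H-F$ is invertible. If $u$ is supported on $Q\cup\{x\}$ and $q=(H-F)^{-1}u$, then
$$\|q_Q\|\le n^{21}\|u\|,\qquad\|q\|\le n^{19}\theta^{-1/2}\|u\| .$$

*Proof.* Suppose $(H-F)q=u$. Then $(H-\zeta D)q=s+\eta Dq$, where $s=u+(F-D)q$ is supported on $Q\cup\{x\}$. The vector $q'=\operatorname{sgn}(H-\zeta D)q$ has $\mathcal M(q')=\mathcal M(q)=:\mathcal M$. By (16),
$$\langle q,\Lambda q\rangle=\langle q',s+\eta Dq\rangle\le n^2\mathcal M\|s\|+n^{-L}\mathcal M^2 .$$
So (17) gives $\mathcal M\le n^8(\|u\|+\|q_{Q'}\|)$. By (15) and (16), $\frac34\|q_{Q'}\|^2\le\|u\|^2+2n^2\mathcal M\|u\|$. Together these give $\mathcal M\le n^{19}\|u\|$, which proves all the claims. $\square$

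### 6.4 Averaging over the unrevealed signs

Let $Q'\in\{Q_1,Q\}$, and let $\mathbb E'$ denote the average over the signs on $Q'$. For $z\in Q'$, let $G^{(z)}$ be $G$ with $D_z$ replaced by $0$, and put $h_z=G^{(z)}_{zz}$. Define
$$F_z=\zeta^2\mathbb E'h_z\ \text{ on }Q',\qquad F=D\ \text{ off }Q',\qquad\Gamma=(H-F)^{-1}.$$

**Lemma 10.** W.o.p., $F_z=o(1)$ and $|(1-F_z^2)\Gamma_{zz}-F_z|\le\sigma$ uniformly on $Q'$. Moreover, every good $x$ with $\rho(x,Q'\setminus\{x\})>R$ satisfies
$$|\Gamma_{xx}|\le3n^{-1/3},\qquad|\Gamma_{xy}-H_{xy}|\le3n^{-2/3}\ \text{ if }|x-y|=1,\qquad|\Gamma_{xy}|\le\sigma\ \text{ if }\rho(x,y)>R .$$

*Proof.* By Markov's inequality, w.o.p. the preceding estimates hold with overwhelming conditional probability over the signs on $Q'$. The exceptional event is negligible under $\mathbb E'$, since $G$ and $G^{(z)}$ have norm at most $1/\eta$.

Lemma 6 and (16) give, for every $y$,
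$$\|Ge_y\|^2\le C\eta^{-1}\log n,\qquad\|(Ge_y)_Q\|^2\le n^{L+5}.$$
The resolvent identity gives
$$(1-\zeta D_zh_z)G_{zy}=G^{(z)}_{zy}.\tag{18}$$
In particular $h_z=G_{zz}/(1+\zeta D_zG_{zz})=O(n^{-1/3})$, so Lemma 9 applies to $F$.

Resampling $z'\in Q'\setminus\{z\}$ changes $G_{zz}$ by at most $2|G_{zz'}G^{z'}_{zz'}|$. By (ES) and Lemma 7,
$$\operatorname{Var}'(h_z)\le Cn^{4-R}n^{L+5}=Cn^{9-3L}.$$

The right side of (18) does not depend on $D_z$, so $\mathbb E'[D_zG_{zy}]=\zeta\,\mathbb E'[h_zG_{zy}]$. Put $g=\mathbb E'Ge_y$ and average the equation $(H-\zeta D)Ge_y=e_y$. This gives
$$(H-F)g=e_y+\alpha-\eta D1_{Q'^c}\,g,\qquad\alpha_z=\zeta^2\operatorname{Cov}'(h_z,G_{zy})1_{z\in Q'} .$$
By Cauchy–Schwarz, $\|\alpha\|^2\le Cn^{14-2L}\le n^{-L}$. Pair the equation with $\Gamma e_x$ and use Lemma 9. For all $x,y$ we get
$$|\Gamma_{xy}-\mathbb E'G_{xy}|\le n^{21}\|\alpha\|+Cn^{19}\sqrt{\eta\theta^{-1}\log n}\le n^{22-L/2}.$$

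The goodness of the points $x$ in the statement does not depend on the signs on $Q'$, so Lemma 7 gives the three entrywise bounds. Finally, (18) and the variance bound give
$$\mathbb E'G_{zz}=\mathbb E'\frac{h_z}{1-\zeta^2h_z^2}=\frac{F_z}{1-F_z^2}+O(n^{-L}).\qquad\square$$

From now on $F,\Gamma$ refer to $Q'=Q_1$, and $\hat F,\hat\Gamma$ refer to $Q'=Q$. Since $H-\hat F$ is invertible, $Q^c$ is free for $H$. Define on $Q$
$$J=-\hat F+(1-\hat F^2)^{1/2}\,\hat\Gamma_{QQ}\,(1-\hat F^2)^{1/2}.$$

If $q\in V^\pm$ vanishes on $(Q^c)^\mp$, then $(H-\hat F)q=(\pm1-\hat F)q_Q$. It follows that $J$ acts as $\pm1$ on $w^{\pm1}q_Q$, where $w=((1-\hat F)/(1+\hat F))^{1/2}$. Thus **$J$ is a rescaling of $H/Q^c$**. It does not depend on the signs on $Q$, and by Lemma 10 all its entries have modulus at most $\sigma\le n^{-C_1}$.

### 6.5 The spectral gap

**Lemma 11.** W.o.p., $\lambda(J)\le1-n^{-140}$.

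*Proof.* For good $x$ with $\rho(x,Q_1)>R$, define $u_x\in\mathbb R^{Q_1}$ by $u_x(y)=(1-F_y^2)^{1/2}\Gamma_{xy}$. Polarizing (15) gives
$$\langle u_x,u_{x'}\rangle=1_{x=x'}+(D_x+D_{x'})\Gamma_{xx'} .$$
By Lemma 10, $\|u_x\|=1+o(1)$ and $\|u_x\|_\infty\le\sigma$. Also $|\langle u_x,u_{x'}\rangle|\ge n^{-1/2}$ for eligible positive neighbours $x,x'$.

For $f\in\mathbb R^{Q_1}$, let $\mathcal E_x=\min_t\|(f-t)u_x\|^2$, attained at $t=g_x$. This is a positive semidefinite quadratic form in $f$ of norm at most $\sigma^2$. Let $\mathcal E$ be the sum of $\mathcal E_x$ over eligible $x$, and let $X$ be the set of positive points outside $B_2$.

**Step 1: $g$ is nearly constant on $X$.** For eligible positive neighbours,
$$(g_x-g_{x'})\langle u_x,u_{x'}\rangle=\langle u_x,(f-g_{x'})u_{x'}\rangle-\langle(f-g_x)u_x,u_{x'}\rangle ,$$
so $(g_x-g_{x'})^2\le Cn(\mathcal E_x+\mathcal E_{x'})$.

For $x\notin B_1$, let $\bar g_x=g_x$ if $x$ is positive, and otherwise let $\bar g_x$ be the value of $g$ at a positive neighbour. By conditions 1 and 2, adjacent $x,x'\notin B_1$ satisfy
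$$(\bar g_x-\bar g_{x'})^2\le Cn\sum_{|z-x|\le3}\mathcal E_z .$$
Apply Cauchy–Schwarz along the geodesics in (b). By translation invariance, the random geodesics between all ordered pairs visit a given vertex at most $(n+1)N$ times in expectation. Hence
$$\sum_{x,y\notin B_2,\ |x-y|\ge n/4}(\bar g_x-\bar g_y)^2\le Cn^6N\mathcal E .$$
Let $t$ be a median of $\bar g$ on $B_2^c$. Each $x$ has at least $N/3$ partners $y$ in this sum that lie weakly on the other side of $t$. So $\sum_{x\in X}(g_x-t)^2\le Cn^6\mathcal E$, and therefore
$$\sum_{x\in X}\|(f-t)u_x\|^2\le Cn^6\mathcal E.\tag{19}$$

**Step 2: each column has large mass on $X$.** Fix $y\in Q_1$, and put $q=\Gamma e_y$ and $v=G_{\eta'}e_y$. We have $q_y,v_y=o(1)$. So (15) gives $\|q_{Q_1}\|=O(1)$ and $\|v\|^2\le2/\eta'$.

Apply (C) to the sum of $v_z^2$ over $z\in Z_1$ with $\rho(y,z)>R$, and take a union bound over good $y$. With Lemma 7 this gives
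$$\|v_{Q_1}\|^2\le v_y^2+4\theta/\eta'+n^{6-R}=o(1).$$
Let $q^*$ be the restriction of $q$ to the positive points outside $Q_1$. Since $(1-H)(1+H)=0$,
$$0=\big\langle(1-(1-\eta')D)v-e_y,\ (1+F)q+e_y\big\rangle=2\eta'\langle v,q^*\rangle-1+o(1).$$
Hence $\|q^*\|^2\ge c/\eta'$.

Next, $Y(q_{Q_1^c})=e_y-(H-F)q_{Q_1}$ has bounded norm, so $\|Yq^*\|=O(1)$ by (13). Lemma 8 now gives
$$\sum_{x\in X}\Gamma_{xy}^2\ge\frac c{n^2\theta}.$$
With (19), this yields $\theta\mathcal E\ge cn^{-8}\min_t\|f-t\|^2$.

**Step 3: passing to $Q$.** Condition on $D$ and $Z_1$, which determine the forms $\mathcal E_x$. Apply (C) to the second scan, on the space $\mathbf 1^\perp$. Since $n^2\sigma^2=o(n^{-8})$, w.o.p.
$$\sum_{x\in Q_2}\mathcal E_x\ge n^{-9}\min_t\|f-t\|^2\quad\text{for all }f\in\mathbb R^{Q_1}.$$

Now let $f\in\mathbb R^Q$, let $t$ be its mean on $Q_1$, and put $\mathcal D=\|[\Gamma_{QQ},f]\|_{HS}^2$. Then
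$$\mathcal D\ge\sum_{x\in Q_2}\|(f_{Q_1}-f_x)u_x\|^2\ge n^{-9}\|f_{Q_1}-t\|^2 .$$
Lemma 9 gives $\|\Gamma_{QQ}\|\le n^{21}$. By the triangle inequality,
$$\|f_{Q_2}-t\|^2\le C\mathcal D+Cn^{42}\|f_{Q_1}-t\|^2 .$$
Thus $\mathcal D\ge n^{-52}\|f-t\|^2$.

Finally, $\Delta=F-\hat F$ is supported on $Q$. For the $Q\times Q$ blocks, the resolvent identity $\Gamma=\hat\Gamma+\hat\Gamma\Delta\Gamma$ implies
$$[\Gamma,f]=(1+\Gamma\Delta)\,[\hat\Gamma,f]\,(1+\Delta\Gamma).$$
So $\|[J,f]\|_{HS}^2\ge cn^{-84}\mathcal D\ge cn^{-136}\|f-t\|^2$. The lemma follows from (2). $\square$

## 7. Proof of Theorem 2

Give the vertices independent uniform marks in $[0,1]$, and order $Q$ by decreasing mark. Condition on $Z_1$, $Z_2$, $Q$ and the signs outside $Q$. By Section 6, w.o.p. $Q^c$ is free and $J$ satisfies the hypotheses of Proposition 3. The signs on $Q$ are still independent and uniform. By (3),
$$\operatorname{tr}J+\sum_{x\in Q}D_x=\operatorname{tr}D .$$
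Hence w.o.p., if $\operatorname{tr}D=0$, the cube minus the last $n^{3C_1}$ points of $Q$ is free for $H$.

Let $Z$ consist of the points of $Z_1\cup Z_2$ with mark at most $n^{3C_1+1}/(\theta N)$. Since $|Q|\ge\theta N/4$, w.o.p. $Z$ contains those last points, and $|Z|\le n^{3C_1+2}$. The set $Z$ is independent of $D$, and its law is invariant under all permutations of the vertices.

Now condition on $\operatorname{tr}D=0$, an event of probability at least $1/N$. W.o.p. the set
$$S=\{x:D_x=-1\}\setminus Z$$
has at least $N/2-n^{3C_1+2}$ points and supports no nonzero vector of $V^-$. So $S$ is independent. Its law is permutation invariant, so a random subset of $S$ with $N/2-n^{3C_1+2}$ points is uniform among sets of that size. This proves Theorem 2 with $C=3C_1+2$. $\square$
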